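# Regular vacuum black lenses: every rod structure can be balanced by black rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every lens space occurs as a horizon component of a regular, asymptotically flat, stationary solution of the five-dimensional vacuum Einstein equations. More generally, every admissible rod structure is realised without conical singularities after finitely many black rings are added. The main tool is the comparison-function method that Grunau and Kühnel used for Hermitian-harmonic maps. We apply it with a single comparison function that is independent of the number and position of the added horizons.

## 1. Introduction

A horizon component of an asymptotically flat five-dimensional vacuum black hole with symmetry $\mathbb R\times T^2$ has cross-section $S^3$, $S^1\times S^2$ or a lens space $L(p,q)$ [HY]. It has been unknown whether nontrivial lens spaces occur. Khuri, Weinstein and Yamada call it "an important open problem to find regular vacuum black holes with lens topology" [KWY], and the problem is still listed as open in December 2026 [ST].

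The best previous results are the following.

- The known regular solutions are the Myers–Perry black holes, black rings, and configurations of rings with at most one spherical black hole. See [ER], [Ar] and the references there.
- The vacuum black lenses of Evslin [Ev] and Chen–Teo [CT] have naked or conical singularities.
- In [KWY] the reduced equations are solved for admissible rod data satisfying a compatibility condition, with any number of horizons. Smoothness at the axes and absence of conical singularities are left open.
- Lucietti and Tomlinson [LT] exclude the simplest $L(n,1)$ rod structure, rigorously in two singly spinning cases and numerically in general.
- Black lenses exist in theories with matter fields [KL], [KR].

In four dimensions, regular asymptotically flat stationary axisymmetric vacuum solutions with several horizons do not exist [HKWX].

A **rod structure** is a division of a line $\Gamma$ by finitely many *junctions* into open intervals, called *rods*. Each rod is either a *horizon rod* or an *axis rod* labelled by a vector $v\in\mathbb R^2\setminus\{0\}$. The leftmost and rightmost rods are axis rods labelled $e_1$ and $e_2$. Two horizon rods are never adjacent, and adjacent axis rods have independent labels. A junction between two axis rods is a *corner*, and any other junction is a *pole*.

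The structure is **admissible** if its labels are primitive integer vectors and $\det(v,v')=\pm1$ at each corner. The label is the generator of $T^2$ that vanishes on the rod. A horizon rod between labels $(1,0)$ and $(q,p)$ has cross-section $L(p,q)$. A horizon rod between equal labels is a ring $S^1\times S^2$.

A **regular solution** is a real-analytic Ricci-flat spacetime $\mathbb R\times\Sigma^4$ with symmetry $\mathbb R\times T^2$ and the following properties.

1. It is globally hyperbolic. In particular it has no closed causal curves.
2. It has one asymptotic end, diffeomorphic to $\mathbb R\times(\mathbb R^4\setminus\text{ball})$, on which $\partial^j(g-g_{\rm Mink})=O(|X|^{-2-j})$ for all $j$.
3. The other ends of $\Sigma$ are finitely many compact horizon cross-sections. There the metric extends analytically across bifurcate Killing horizons.

Conical and orbifold singularities are not allowed.

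**Theorem 1.** *Given any admissible rod structure, there are finitely many disjoint compact intervals inside its axis rods such that turning them into horizon rods gives the rod structure of a regular solution.*

**Corollary 2.** *Let $Y_1,\dots,Y_l$ be any lens spaces or copies of $S^3$. There is a regular solution whose horizon cross-section is the disjoint union of $Y_1,\dots,Y_l$ and finitely many copies of $S^1\times S^2$.*

*Proof of the corollary.* For each $L(p,q)$, including $S^3=L(1,0)$, place a horizon rod between labels $e_1$ and $(q,p)$. Return to $e_1$ through admissible corners, using the Euclidean algorithm. Finish with a corner from $e_1$ to $e_2$ and apply Theorem 1. ∎

Thus every topology allowed by [HY] occurs in vacuum. Our horizons are disconnected. We do not decide whether a lens space can be the *only* horizon component, and we do not bound the number of rings.

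**Method.** Grunau and Kühnel [GK, Theorem 1] dominate the tension of an approximate map by $-\Delta V$, solve Dirichlet problems on an exhaustion, and conclude that the solution lies within distance $V$ of the approximate map. Related arguments appear in [Ni], [We] and [KWY]. We use the fact that this bound depends on nothing but $V$.

First, a small $V$ lets us glue any rod structure inside two rapidly rotating rings. This makes the cone angles on all bounded axis rods less than $2\pi$. Second, a fixed $V$ controls arbitrarily long chains of small rings placed on these rods. Their mutual attraction raises the cone angles, and Brouwer's theorem makes all of them exactly $2\pi$. Static chains of black holes go back to [IK] and [My].

## 2. The reduced equations

Let $(\rho,z)$ be cylindrical coordinates on $\mathbb R^3$ with axis $\Gamma$, and let $r=\sqrt{\rho^2+z^2}$. All functions on $\mathbb R^3\setminus\Gamma$ are axisymmetric.

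Let $\mathcal P=SL(3,\mathbb R)/SO(3)$ be the space of positive quadratic forms of determinant one, with the nonpositively curved metric $\frac18\operatorname{tr}(\Phi^{-1}d\Phi)^2$. We write $\Phi=(f,\omega)$, where $f$ is a positive form on $\mathbb R^2$, $\omega$ is a covector, and
$$\Phi(s,v)=f(v,v)+\frac{(s-\omega\cdot v)^2}{\det f},\qquad (s,v)\in\mathbb R\times\mathbb R^2 .$$
Translations of $\omega$ are isometries. So are the maps $T_M(f,\omega)=(M^TfM,(\det M)M^T\omega)$ for $M\in GL(2,\mathbb R)$. The functions $\log f(v,v)$ and $\log\det f$ are Lipschitz on $\mathcal P$.

We use Maison's reduction [Ma]. If $\Phi:\mathbb R^3\setminus\Gamma\to\mathcal P$ is harmonic, that is $\operatorname{div}(\Phi^{-1}\nabla\Phi)=0$, then
$$g=-N^2dt^2+f_{ij}(d\phi^i+\beta^idt)(d\phi^j+\beta^jdt)+e^{2\nu}(d\rho^2+dz^2)\tag{1}$$
is Ricci-flat. Here the $\phi^i$ have period $2\pi$, $N=\rho/\sqrt{\det f}$ and $e^{2\nu}=e^{2\gamma}/\det f$. The functions $\beta^i,\gamma$ solve the integrable equations
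$$d\beta^i=\frac{\rho}{\det f}f^{ij}*d\omega_j,\qquad D\gamma=\rho\langle D\Phi,D\Phi\rangle,\qquad D=\partial_\rho-i\partial_z ,$$
where $*$ is the Hodge star of the half-plane.

In any basis of $\mathbb R^2$ of determinant $\pm1$, write
$$f=e^{2u_1}(d\phi^1)^2+e^{2u_2}(d\phi^2+h\,d\phi^1)^2,\qquad u_0=-u_1-u_2,\qquad n=\log N,$$
$$\theta_1=e^{u_2-u_1}dh,\qquad\theta_2=e^{u_0-u_2}d\omega_2,\qquad\theta_3=e^{u_0-u_1}(d\omega_1-h\,d\omega_2).$$
The metric of $\mathcal P$ is $\frac12\sum du_a^2+Q$, where $Q=\frac14\sum\theta_a^2$. The harmonic map equations therefore include
$$2\Delta n=|\theta_2|^2+|\theta_3|^2,\qquad 2\Delta(n+u_2)=|\theta_1|^2+|\theta_3|^2.\tag{2}$$
The equations for $\beta$ and $\nu$ become
$$d\beta^1=e^{n-u_1}*\theta_3,\qquad d\beta^2+h\,d\beta^1=e^{n-u_2}*\theta_2,\tag{3}$$
$$D\nu\,D\log\rho=\tfrac12\big[(Dn)^2+(Du_1)^2+(Du_2)^2-(D\log\rho)^2\big]+Q(D,D).\tag{4}$$
Equation (4) has the same form in all conformal coordinates.

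We use three standard facts.

- If $\Phi$ is harmonic and $\Psi$ is smooth with tension $\tau(\Psi)$, then weakly $\Delta\, d(\Phi,\Psi)\ge-|\tau(\Psi)|$ ([SY], [We]).
- The Dirichlet problem for harmonic maps into $\mathcal P$ is uniquely solvable on smooth bounded domains [HKW]. Harmonic maps with image in a fixed bounded set satisfy interior derivative estimates [Ch].
- The line $\Gamma$ is polar. Hence bounded subharmonic functions extend across it, and it may be ignored in the maximum principle for such functions.

## 3. One comparison function for all added horizons

**Rod data** $\mathcal D$ consist of a rod structure and a constant covector $c$ on each axis rod. The two constants at a corner must agree. For $p\in\Gamma$, let $r_p$ be the distance to $p$ and put
$$s_1=x_1^2=r_p+(z-p),\qquad s_2=x_2^2=r_p-(z-p).$$
Then $\rho=x_1x_2$, and $(x_1,x_2)$ are conformal coordinates. On $\Gamma$, $x_1$ vanishes to the left of $p$ and $x_2$ to the right.

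At a junction $p$ define the harmonic map $\Psi_p$ by $\omega=c$, $f(v,v')=0$ and the following rule.

- At a corner with left label $v$ and right label $v'$, set $f(v,v)=s_1$ and $f(v',v')=s_2$.
- At a pole with label $v$ on its left, fix any $v'$ independent of $v$ and set $f(v,v)=s_1$, $f(v',v')=1$. If the axis rod is on the right, reflect $z$.

For the model at infinity take $p=0$ and $\Psi_\infty=(\operatorname{diag}(s_1,s_2),\chi)$. Here $\chi$ interpolates between the constants of the two unbounded rods, by a fixed cutoff function of $z/r$ that is constant near $\pm1$. Scaling gives $|\tau(\Psi_\infty)|\le Cr^{-7/2}$ for $r\geq1$.

A map $\Phi$ has **type $\mathcal D$** if $d(\Phi,\Psi_\infty)\to0$ at infinity and, for each junction $p$, the function $d(\Phi,\Psi_p)$ is bounded near $p$ and near every point of the two adjacent rods. This notion does not depend on the lengths of the labels or on the choice of origin.

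Let $E$ be a finite union of nondegenerate compact intervals in the closures of the bounded axis rods, possibly empty. Define $\mathcal D_E$ by turning $E$ into horizon rods and merging horizon rods that touch. The labels and constants on the remaining axis rods are unchanged.

For a bounded set $S\subset\Gamma$ put
$$U_S(x)=-\frac12\int_S\frac{da}{|x-a|}.$$
This function is harmonic off $\overline S$, and
$$U_S\le0,\qquad|\nabla U_S|\le\frac{\pi}{2\rho}.\tag{5}$$
Also $U_S-\log\rho$ is smooth near interior points of $S$. For a half-line ending at $p$, let $U_S$ be whichever of $\log x_1,\log x_2$ is singular on it.

**Proposition 3.** *There is a unique harmonic map $\Phi_E$ of type $\mathcal D_E$. For the maps $\Psi^E$ constructed below,*
$$d(\Phi_E,\Psi^E)\le \frac{C}{1+r},\tag{6}$$
*where $C$ depends on $\mathcal D$ but not on $E$.*

*Proof.* For each junction $p$ of $\mathcal D$, modify $\Psi_p$ by replacing the function $s_i$ belonging to an adjacent axis rod $I$ with $\exp(2U_{I\setminus E})$. The result $\Psi_p^E$ is harmonic, since it takes values in a flat and has harmonic coordinates there.

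Work first in a fixed tube around $\Gamma$. Along each rod of $\mathcal D$, interpolate between the models at its two ends, using $\Psi_\infty$ at an infinite end. Use a fixed cutoff in $z$ that varies only on a compact subinterval of the rod, chosen far out on the unbounded rods.

On a horizon rod of $\mathcal D$, interpolate $(f,\omega)$ linearly. Both models are bounded in $C^2$ in the transition region, uniformly in $E$.

On an axis rod $I$, take a unimodular basis whose first vector is the label. Both models have the form
$$\omega=c,\qquad f=e^{2U}(d\phi^1+k\,d\phi^2)^2+e^{2b}(d\phi^2)^2 .$$
In the transition region $U-U_{I\setminus E}$, $k$ and $b$ are uniformly bounded in $C^2$. Interpolate these three functions. The tension is then bounded by a constant times
$$|\Delta U|+|\Delta b|+e^{2(U-b)}|\nabla k|^2+e^{U-b}\big|\Delta k+2\nabla(U-b)\cdot\nabla k\big|.$$
By (5) this is at most $C/\rho$.

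Outside a large ball use $\Psi_\infty$. In the remaining compact region, which avoids $\Gamma$, patch with a fixed partition of unity. We obtain a map $\Psi^E$ of type $\mathcal D_E$ with
$$|\tau(\Psi^E)|\le C\big(\rho^{-1}\mathbf 1_{\{r\le R_0\}}+(1+r)^{-7/2}\big),$$
where $C$ and $R_0$ are independent of $E$. The right side is locally in $L^{7/4}$ and decays faster than $r^{-3}$. Its Newtonian potential $V$ therefore satisfies $0<V\le C/(1+r)$.

Now argue as in [GK]. Exhaust $\mathbb R^3\setminus\Gamma$ by smooth bounded axisymmetric domains. Let $\Phi_j$ be harmonic on the $j$-th domain, with boundary values $\Psi^E$. The function $d(\Phi_j,\Psi^E)-V$ is subharmonic and negative on the boundary, so $d(\Phi_j,\Psi^E)\le V$. A subsequence converges to a harmonic map satisfying (6).

The distance between two harmonic maps of the same type is bounded, subharmonic and tends to zero at infinity. Hence it vanishes. ∎

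## 4. Regularity and cone angles

On an axis rod with label $v$ put $\ell=\sqrt{f(v,v)}$. On a horizon rod put $\ell=N$. Define
$$\alpha=\lim_{\rho\to0}\log\frac{\rho e^\nu}{\ell}.$$
For a primitive integer label, the cone angle is $2\pi e^{-\alpha}$.

**Proposition 4.** *Let $\Phi$ be the harmonic map of type $\mathcal D$.*

*(a) The limit $\alpha$ exists and is constant on each rod. If the subscripts $-$ and $+$ denote the rods to the left and right of a junction $p$, then*
$$\alpha_--\alpha_+=\lim_{x\to p}\log\frac{x_1\ell_+}{x_2\ell_-}.\tag{7}$$

*(b) The additive constant in $\nu$ can be chosen so that $2re^{2\nu}=1+O(1/r)$. Then $\alpha=0$ on both unbounded rods. We always make this choice.*

*(c) If $\mathcal D$ is admissible and $\alpha=0$ on every axis rod, then (1) defines a regular solution.*

*Proof.* We view the harmonic map equation as a Hermitian–Yang–Mills equation, following Witten [Wi]. The lift to $\mathbb C^2$ at a junction is Kronheimer's device for singular monopoles [Kr].

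*Step 1: removing the singularity.* Fix a junction and translate $\omega$ so that $c=0$. At a pole assume that the axis rod is on the left. Use a basis of determinant $\pm1$ proportional to $(v,v')$. Rescaling a label changes both sides of (7) equally, so we may assume that the labels are basis vectors.

Regard $\Phi$ as a function of $\zeta\in\mathbb C^2$ through $x_j=|\zeta_j|$. Since $\rho=x_1x_2$, the harmonic map equation says that $\Phi$ solves
$$\sum_j\partial_{\bar\zeta_j}(H^{-1}\partial_{\zeta_j}H)=0\tag{8}$$
off $Z=\{\zeta_1\zeta_2=0\}$. So does $H=\Lambda^*\Phi\Lambda$ for any invertible holomorphic $\Lambda$. Choose
$$\Lambda=\operatorname{diag}(\zeta_1\zeta_2,\zeta_1^{-1},\zeta_2^{-1})\ \text{ at a corner},\qquad\Lambda=\operatorname{diag}(\zeta_1,\zeta_1^{-1},1)\ \text{ at a pole}.$$
The type condition says that $H$ and $H^{-1}$ are locally bounded over the junction and its two rods.

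By (8), $\Delta\operatorname{tr}H\ge C^{-1}|\nabla H|^2$. Since $Z$ is polar, $\operatorname{tr}H$ extends subharmonically, and so $\nabla H\in L^2_{\rm loc}$. Logarithmic cutoffs show that $H\in W^{1,2}_{\rm loc}$ solves (8) weakly across $Z$.

Bando and Siu [BS, Proposition 1] prove that a $W^{1,2}$ weak solution with $H,H^{-1}$ bounded has Hölder continuous first derivatives, with interior estimates depending only on these bounds. By elliptic regularity $H$ is real analytic, with interior estimates of all orders.

*Step 2: the coefficients.* Write $\mathcal A$ for an unspecified analytic function of $(s_1,s_2)$. Put $\sigma=s_2$ at a corner and $\sigma=1$ at a pole.

Each entry of $H$ has a fixed weight under rotations of $\zeta_1,\zeta_2$. By its power series, it equals $\mathcal A$ times the lowest monomial of that weight. Thus $\Phi_{00}=\mathcal A/(s_1\sigma)$ with positive numerator, $\Phi_{01}=s_1\mathcal A$ and $\Phi_{02}=\sigma\mathcal A$. Treating the other entries in the same way gives
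$$f_{11}=s_1a_1,\quad f_{22}=\sigma a_2,\quad f_{12}=s_1\sigma a_3,\quad\omega_1=s_1^2\sigma\mathcal A,\quad\omega_2=s_1\sigma^2\mathcal A,\tag{9}$$
with $a_i=\mathcal A$ and $a_1,a_2>0$. Consequently $h=s_1\mathcal A$ and
$$\begin{aligned}\theta_1&=\sqrt\sigma\,(\mathcal A\,dx_1+x_1x_2\mathcal A\,dx_2),\\ \theta_2&=\sigma\mathcal A\,dx_1+x_1x_2\mathcal A\,dx_2,\\ \theta_3&=x_1\sqrt\sigma\,\mathcal A\,dx_1+s_1(x_2/\sqrt\sigma)\mathcal A\,dx_2.\end{aligned}$$
By (3), $d\beta^i=(s_2/\sigma)\mathcal A\,ds_1+\mathcal A\,ds_2$. Hence $\beta^i=\mathcal A$, and $\beta$ is constant on horizon rods.

At a corner write $(u_1,u_2,n)=(\log x_1+p_1,\log x_2+p_2,p_3)$. At a pole write $(u_1,n,u_2)$ in this form. In both cases $p_i=\mathcal A$. The tensor $P=\frac12\sum dp_i^2+Q$ is analytic in $(x_1,x_2)$ and invariant under both coordinate reflections.

Put $e^{2\lambda}=(s_1+s_2)e^{2\nu}$. With $D=\partial_{x_1}-i\partial_{x_2}$, equation (4) becomes
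$$(x_2-ix_1)D\lambda=x_2Dp_1-ix_1Dp_2+x_1x_2P(D,D).\tag{10}$$
So $\lambda=\mathcal A$ away from the origin, and $\nabla\lambda$ is bounded near the origin. The imaginary part of (10) reads
$$x\cdot\nabla\lambda=x_2\partial_2p_1+x_1\partial_1p_2+2x_1x_2P_{12}.$$
The right side is of class $\mathcal A$ and vanishes at the origin. Radial integration gives $\lambda=\mathcal A$ there too.

By (10), $\lambda-p_1$ is constant on $x_1=0$ and $\lambda-p_2$ is constant on $x_2=0$. These constants are $\alpha_-$ and $\alpha_+$. Evaluating at the origin proves (a).

Steps 1 and 2 are local. Near an interior point of an axis rod, we may use the pole formulas with any centre to the right of that point.

*Step 3: infinity.* Use the corner formulas with $p=0$. Rescale the region $|\zeta|\sim R$ to unit size and apply $T_{R^{-1}\mathrm{Id}}$. Cover the region by two sectors, each avoiding one component of $Z$. In each sector, subtract from $\omega$ the constant of the rod that it meets.

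By (6), $H-\mathrm{Id}=O(R^{-2})$. By Step 1, equation (8) is a homogeneous linear elliptic system for $H-\mathrm{Id}$ whose coefficients are bounded in every $C^j$. Hence $H-\mathrm{Id}=O(R^{-2})$ in every $C^j$. By Step 2 the same holds for the rescaled quantities $a_1-1$, $a_2-1$, $a_3$, $p_i$, $d\lambda$ and $d\beta$.

Summing over dyadic annuli shows that $\lambda$ and $\beta$ have limits at infinity. Normalise both limits to zero. In the original scale, $\lambda=O(R^{-2})$ and $\beta=O(R^{-3})$, with the corresponding derivative bounds. Since $\lambda-p_i\to0$, part (b) follows.

*Step 4: the spacetime.* For admissible data the bases above can be taken to be lattice bases. At a corner, and at infinity, put $X_j=x_je^{i\phi^j}$. The spatial metric is
$$e^{2\lambda}|dX|^2+\sum_{j=1}^2\frac{a_j-e^{2\lambda}}{s_j}(s_jd\phi^j)^2+2a_3(s_1d\phi^1)(s_2d\phi^2).$$
The condition $\alpha=0$ says that $a_j=e^{2\lambda}$ on $s_j=0$. So this metric is analytic, as are the lapse $N>0$ and the shift $\beta^j\partial_{\phi^j}$. Step 3 gives the required decay.

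At a pole, treat $X_1$ in the same way. Pass to corotating angles, so that $\beta=s_2\mathcal A$. Let $\kappa>0$ be the constant value of $e^{p_2-\lambda}$ on the horizon rod, and put $X_\pm=x_2e^{\pm\kappa t}$. Both $s_2$ and $s_2dt$ are analytic in $X_\pm$, and
$$e^{2\lambda}dx_2^2-N^2dt^2=e^{2\lambda}dX_+dX_-+\frac{\kappa^2e^{2\lambda}-e^{2p_2}}{s_2}(s_2dt)^2 .$$
This gives the analytic extension across a bifurcate Killing horizon.

Finally, $N>0$ in the exterior, so $t$ is a time function. The projection of a causal curve to the orbit space has speed at most $N$. The functions $N$ and $\beta$ are bounded, and $N$ is at most a constant times the distance to the horizons. So over a bounded interval of $t$, a causal curve stays in a compact set and has bounded velocity. The level sets of $t$ are therefore Cauchy surfaces. ∎

Write $\alpha_E$ for the function $\alpha$ of $\Phi_E$.

**Lemma 5.** *The maps $\Phi_E$ and the functions $\nu_E$ are bounded on compact subsets of $\{\rho>0\}$, uniformly in $E$. Suppose that $|E_j\triangle E|\to0$, and that an open subinterval $J$ of an axis rod is disjoint from $E$ and from all $E_j$. Then $\alpha_{E_j}(J)\to\alpha_E(J)$.*

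*Proof.* By (6), the interior estimates and the estimates of Step 3 are uniform in $E$. With (4) this proves the first claim.

Off $\Gamma$ we have $\Psi^{E_j}\to\Psi^E$ locally uniformly. Every subsequential limit of $\Phi_{E_j}$ thus satisfies (6), and so equals $\Phi_E$. By (4) and the uniform normalisation at infinity, $\nu_{E_j}\to\nu_E$ off $\Gamma$.

Near a point of $J$, the matrices $H_j^{\pm1}$ of Step 1 are uniformly bounded, so they converge smoothly across the axis. By (10), the functions $\lambda-p_1$ converge up to the axis. ∎

## 5. Making all cone angles small

### The over-rotating ring

We use the unbalanced Emparan–Reall ring [ER], with its shape parameter fixed at $1/2$. For $\frac12<b<1$ let
$$F(\xi)=1+b\xi,\qquad G(\xi)=(1-\xi^2)(1+\xi/2),\qquad q^2=b\,(b-\tfrac12)\frac{1+b}{1-b}.$$
On the rectangle $-1<x<1$, $-2<y<-1$, the following metric is Ricci-flat:
$$-\frac{F(y)}{F(x)}\Big(dt-q\frac{1+y}{F(y)}d\phi^2\Big)^2+\frac{F(x)}{(x-y)^2}\Big[\frac{G(x)}{F(x)}(d\phi^1)^2-\frac{G(y)}{F(y)}(d\phi^2)^2+\frac1{4(1-b)}\Big(\frac{dx^2}{G(x)}-\frac{dy^2}{G(y)}\Big)\Big].$$
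It has the form (1), with $f_{12}=\omega_1=0$ and
$$\rho=\frac{\sqrt{-G(x)G(y)}}{(x-y)^2},\qquad z=\frac{(1-xy)(4+x+y)}{4(x-y)^2},$$
$$f_{11}=\frac{G(x)}{(x-y)^2},\qquad \omega_2=\pm\frac{q(1-x)(1+x/2)(1+y)^2}{F(x)(x-y)^2},$$
$$f_{22}=-\frac{1+y}{F(x)}\Big[q^2+b^2-\frac{by}2+\Big(b+\frac{F(x)}{x-y}\Big)\frac{(1-y)(1+y/2)}{x-y}\Big].$$
The last bracket is positive, so $f$ is positive definite. From left to right, the rods are $x=-1$ (label $e_1$), $y=-2$ (horizon), $x=1$ (label $e_1$) and $y=-1$ (label $e_2$).

This map has the corresponding type. Near each junction, $s_1$ and $s_2$ are comparable to the distances to the two sides of the rectangle, and the displayed formulas give the local bounds. At infinity put $X=1+x$, $Y=-1-y$ and $W=X+Y$. Then $f_{11}$ and $r+z$ both equal $XW^{-2}(1+O(W))$, while $f_{22}$ and $r-z$ both equal $YW^{-2}(1+O(W))$. Also $\omega-\chi=O(XY/W^2)$. So the distance to $\Psi_\infty$ is $O(W)=O(1/r)$.

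On the bounded axis rod $x=1$ the metric gives
$$e^\alpha=B:=\frac13\sqrt{\frac{1+b}{1-b}},$$
which tends to infinity as $b\to1$.

Translate the corner to the origin. There $\omega=0$. Let $\alpha_1,\alpha_2$ be the values of $\alpha$ to its left and right, and put $L=\operatorname{diag}(e^{\alpha_1},e^{\alpha_2})$. For this ring $L=\operatorname{diag}(B,1)$. Reflecting $z$ and exchanging $e_1,e_2$ gives a *mirror ring* with $L=\operatorname{diag}(1,B)$.

### Insertion at the corner

**Lemma 6.** *Take either ring, and any rod data $\mathcal D$. Replace the corner of the ring by a copy of the rod structure of $\mathcal D$ scaled by $\varepsilon$, changing the label $v$ of each bounded axis rod of $\mathcal D$ to $Lv$. There are constants $c$ for this structure such that, as $\varepsilon\to0$, the value of $\alpha$ on each axis rod converges to its value on the corresponding rod of the ring, or the corresponding bounded rod of $\mathcal D$.*

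*Proof.* Let $(f_R,\omega_R)$ be the ring, and let $\lambda_0$ be the value of its function $\lambda$ at the corner. Put $M=e^{\lambda_0}L^{-1}$ and $f_0=M\operatorname{diag}(s_1,s_2)M$. By (9), the ring is within distance $O(r)$ of $(f_0,0)$ near the origin.

Let $\Phi_{\mathcal D}$ be the harmonic map of type $\mathcal D$, and define
$$\Phi^{\rm in}(x)=T_{\sqrt\varepsilon M}\Phi_{\mathcal D}(x/\varepsilon).$$
By (6), for $r\ge C\varepsilon$ this harmonic map is within $O(\varepsilon/r)$ of $(f_0,\chi_\varepsilon)$. Here $\chi_\varepsilon$ is $\varepsilon^{3/2}$ times a fixed function of $z/r$ that is constant near $\pm1$. Put
$$\Phi^{\rm out}=(f_R,\omega_R+\chi_\varepsilon).$$
Then
$$d(\Phi^{\rm in},\Phi^{\rm out})\le C\sqrt\varepsilon\qquad\text{for }\sqrt\varepsilon\le r\le2\sqrt\varepsilon.\tag{11}$$
Give the new rod structure the constants of $\Phi^{\rm in}$ inside this shell and those of $\Phi^{\rm out}$ outside it. They agree on the shell. Let $\Phi_\varepsilon$ be the harmonic map with these data.

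The tension of $\Phi^{\rm out}$ is supported in a region $\rho\ge r/C$. There the rescalings of the ring to unit annuli are uniformly bounded in $C^2$. Hence $|\tau(\Phi^{\rm out})|\le C\varepsilon^{3/2}r^{-7/2}$ for $r\ge\sqrt\varepsilon$. The Newtonian potential of this bound, restricted to $r\ge\sqrt\varepsilon$, is at most $C\varepsilon^{3/4}$.

Let $\mu<\infty$ be the supremum of $d(\Phi_\varepsilon,\Phi^{\rm out})$ on the sphere $r=\sqrt\varepsilon$. Outside the sphere this distance is bounded and tends to zero at infinity. The maximum principle gives
$$d(\Phi_\varepsilon,\Phi^{\rm out})\le \mu\sqrt\varepsilon/r+C\varepsilon^{3/4}\qquad(r\ge\sqrt\varepsilon).$$
In the ball $r\le2\sqrt\varepsilon$, the function $d(\Phi_\varepsilon,\Phi^{\rm in})$ is bounded and subharmonic. By (11) it is therefore at most $\mu/2+C\sqrt\varepsilon$. Using (11) again gives $\mu\le\mu/2+C\sqrt\varepsilon$. So both distances are $O(\sqrt\varepsilon)$ on their respective regions.

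It follows that each jump (7) for $\Phi_\varepsilon$ differs by $O(\sqrt\varepsilon)$ from the corresponding expression for $\Phi^{\rm out}$ or $\Phi^{\rm in}$. Summing jumps inward from the unbounded rods proves the claim for the rods of the ring.

For $\Phi^{\rm in}$, the length of $Lv$ at $x$ is $\sqrt\varepsilon e^{\lambda_0}$ times the length of $v$ for $\Phi_{\mathcal D}$ at $x/\varepsilon$. This factor is the same for all $v$. The lapse also changes by a constant factor, which cancels between the two poles of each horizon. Hence, using the labels $Lv$ throughout, differences of $\alpha$ between axis rods of the inserted copy converge to those of $\mathcal D$. On its leftmost rod, with label $Le_1=e^{\alpha_1}e_1$, the value of $\alpha$ tends to $\alpha_1-\alpha_1=0$, as in $\mathcal D$. This proves the remaining claim. ∎

**Proposition 7.** *Given an admissible rod structure, one can add a horizon rod inside each unbounded rod, and choose the constants $c$, so that $\alpha>0$ on every bounded axis rod.*

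*Proof.* Let $\mathcal D$ be the given structure with all $c=0$, and write $\alpha_{\mathcal D}$ for its function $\alpha$. Choose $B>1$ so that $\alpha_{\mathcal D}+\log B>0$ on all its axis rods.

Insert $\mathcal D$ into the mirror ring, and then insert the result into the original ring. Each bounded axis rod of $\mathcal D$ now has label $Bv$, with $\alpha$ as close to $\alpha_{\mathcal D}$ as we wish. The two new bounded axis rods have labels $e_1,e_2$, with $\alpha$ as close to $\log B$ as we wish.

Replace each label $Bv$ by $v$. This leaves the harmonic map unchanged and adds $\log B$ to $\alpha$. Finally, a homothety and a translation restore the original junctions without changing $\alpha$ on the axis rods. ∎

## 6. A uniform attraction estimate

From now on $\mathcal D$ denotes the data of Proposition 7. Every rod adjacent to one of its bounded axis rods is bounded.

**Proposition 8.** *Let $I$ be a bounded axis rod of $\mathcal D$ and let $z_0\in I\setminus E$. Let $p$ be an endpoint of $I$ nearest to $z_0$, and let $I'$ be the other rod of $\mathcal D$ at $p$. Put*
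$$\mathcal I(z_0)=\iint_{\substack{a,b\in I'\cup(E\cap I)\\ a<z_0<b}}\frac{da\,db}{(b-a)^2}.$$
*Then $\alpha_E(z_0)\le C_0-\frac12\mathcal I(z_0)$, where $C_0$ is independent of $E$ and $z_0$.*

*Proof.* All constants below are independent of $E$ and $z_0$. Take a lattice basis whose first vector is the label of $I$. If $I'$ is an axis rod, take its label as the second vector.

Put $w=\nu+\log\rho-u_1$. By Section 4, $w$ tends to $\alpha_E(z_0)$ at $z_0$. With $D=\partial_\rho-i\partial_z$, equation (4) gives
$$Dw=\frac\rho2\big[(Dn)^2+(Du_2)^2+(Dn+Du_2)^2\big]+\rho\,Q(D,D).\tag{12}$$

*A static comparison.* Let $S$ be the horizon part of $I\cup I'$ in $\mathcal D_E$, and let $T$ be the axis part of $I'$. These sets are disjoint, and $S\cup T=I'\cup(E\cap I)$ up to finitely many points.

Let $\vartheta_{ab}(x)$ be the angle subtended at $x$ by $a,b\in\Gamma$. Define
$$K_S(x)=-\frac14\iint_{S\times S}\frac{1-\cos\vartheta_{ab}(x)}{(a-b)^2}\,da\,db\le0 .$$
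Differentiation gives $D\cos\vartheta_{ab}=(a-b)^2\rho\,D(r_a^{-1})D(r_b^{-1})$. Hence $DK_S=\rho(DU_S)^2$. Since $\vartheta_{ab}\le|a-b|/\rho$, we also have $|K_S|\le|S|^2/(8\rho^2)$.

Set $\bar w=\frac12(K_S+K_T+K_{S\cup T})$. At $z_0$, the angle $\vartheta_{ab}$ is $\pi$ when $z_0$ separates $a$ from $b$, and is zero otherwise. Therefore
$$\bar w(z_0)\le\tfrac12K_{S\cup T}(z_0)=-\tfrac12\mathcal I(z_0).\tag{13}$$

*The error.* Let $r_0$ be one eighth of the least rod length of $\mathcal D$. Write $B_t$ for the ball of radius $t$ about $z_0$. By the construction of $\Psi^E$ and by (6), $d(\Phi_E,\Psi^E_p)\le C$ on $B_{2r_0}$. Also $|\log\rho-U_{I\cup I'}|\le C$ there. Hence the functions
$$\delta_1=n-U_S,\qquad\delta_2=n+u_2-U_{S\cup T}$$
satisfy $|\delta_i|\le C_1$ on $B_{2r_0}$. By (2) they are subharmonic, and $\sum|\theta_a|^2\le2(\Delta\delta_1+\Delta\delta_2)$. From (5) and (12),
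$$|\nabla(w-\bar w)|\le C\sum_{i=1}^2\big(|\nabla\delta_i|+\rho|\nabla\delta_i|^2+\rho\,\Delta\delta_i\big).\tag{14}$$

Extend $\delta_i$ subharmonically across $\Gamma$, with Riesz measure $\mu_i$. Apply Jensen's formula to $\delta_i$ and to the bounded subharmonic function $(\delta_i+C_1)^2$. This gives
$$\int_{B_{3r_0/2}}\frac{d\mu_i(x)}{|x-z_0|}+\int_{B_{r_0}}\frac{|\nabla\delta_i|^2}{|x-z_0|}\,dx\le C.$$
The Riesz decomposition gives
$$|\nabla\delta_i(x)|\le C+C\int_{B_{3r_0/2}}\frac{d\mu_i(y)}{|x-y|^2}\qquad(x\in B_{r_0}).$$
Since $\int_{\mathbb R^3}|x-y|^{-2}|x-z_0|^{-2}dx=C/|y-z_0|$, it follows that $\int_{B_{r_0}}|\nabla\delta_i|\,|x-z_0|^{-2}dx\le C$.

Combining these bounds with (14) and $\rho\le|x-z_0|$ yields
$$\int_{B_{r_0}}\frac{|\nabla(w-\bar w)|}{|x-z_0|^2}\,dx\le C.$$
Write this integral in polar coordinates about $z_0$. There is a radius of $B_{r_0}$, making an angle of at least $\pi/4$ with $\Gamma$, along which $w-\bar w$ varies by at most $C$. At its outer end $\rho\ge r_0/\sqrt2$. There $\bar w$ is uniformly bounded, and so is $w$ by Lemma 5. Thus $|\alpha_E(z_0)-\bar w(z_0)|\le C$, and (13) finishes the proof. ∎

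## 7. Proof of Theorem 1

Let $I_1,\dots,I_K$ be the bounded axis rods of $\mathcal D$, with lengths $L_k$. We know that $\alpha_\emptyset(I_k)>0$. By Lemma 5 there is $\eta\in(0,\min L_k)$ such that, for every $k$,
$$|E|\le K\eta\ \text{ and }\ E\cap I_k=\emptyset\quad\Longrightarrow\quad\alpha_E(I_k)>0.\tag{15}$$
Next fix an even integer $m\ge4$ with
$$\frac{\eta^2\log(m/2)}{64L_k^2}>C_0\qquad\text{for all }k.\tag{16}$$
This is possible because $C_0$ does not depend on the number of added horizons.

In $\overline{I_k}$ place $m$ intervals of equal length $t_k/m$, where $0<t_k\le\eta$. Let the $m+1$ gaps, including the two at the ends, have lengths $(L_k-t_k)g_{kj}$. Here $g_k=(g_{k0},\dots,g_{km})$ lies in the closed standard simplex $\Delta^m$. Let $E$ be the union of all these intervals. Define
$$A_{kj}=\begin{cases}\exp\alpha_E(j\text{-th gap of }I_k),&g_{kj}>0,\\0,&g_{kj}=0,\end{cases}\qquad A_k^*=\max_jA_{kj}>0.$$
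We need parameters for which every $A_{kj}$ equals $1$.

**(i) Each $A_{kj}$ is continuous.** Where $g_{kj}>0$ this is Lemma 5. Suppose instead that the length $s$ of the gap tends to zero while $t_k$ stays bounded below. The gap is then flanked by two intervals of a fixed length $l>0$ contained in $I'\cup(E\cap I_k)$. For an end gap, one of them lies in $I'$. Hence
$$\mathcal I\ge\log\frac{(s+l)^2}{s(s+2l)}\to\infty,$$
and $A_{kj}\to0$ by Proposition 8.

**(ii) There is $t_*\in(0,\eta)$ such that $A_k^*>1$ whenever $t_k\le t_*$.** Otherwise, for some $k$, there is a sequence of parameters with $t_k\to0$ and $A_k^*\le1$. Pass to a subsequence along which all parameters converge. The sets $E$ converge in measure to a set satisfying the hypothesis of (15). The longest gap in $I_k$ has length at least $(L_k-\eta)/(m+1)$, so along a further subsequence it contains a fixed open interval. Lemma 5 and (15) give a contradiction.

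**(iii) If $t_k=\eta$ and all $g_{kj}>0$, then $A_{kj}<1$ for some $j$.** Write the intervals in $I_k$ as $[a_i,b_i]$, in increasing order. For $1\le d<m$, each point lies in at most $d+1$ of the intervals $[a_i,b_{i+d}]$. Hence $\sum_{i=1}^{m-d}(b_{i+d}-a_i)\le(d+1)L_k$. By convexity,
$$\sum_{i=1}^{m-d}\frac1{(b_{i+d}-a_i)^2}\ge\frac{(m-d)^3}{(d+1)^2L_k^2}.$$
Let $\mathcal I_j$ be the value of $\mathcal I$ at the midpoint of the $j$-th gap. The intervals numbered $i$ and $i+d$ are separated by $d$ gaps, so
$$\sum_{j=1}^{m-1}\mathcal I_j\ge\frac{\eta^2}{m^2}\sum_{d=1}^{m/2}\frac{d\,(m-d)^3}{(d+1)^2L_k^2}\ge\frac{m\,\eta^2\log(m/2)}{32L_k^2}.$$
By (16), some $\mathcal I_j$ exceeds $2C_0$. Proposition 8 then gives $A_{kj}<1$.

**The fixed point.** On the compact convex set $([t_*,\eta]\times\Delta^m)^K$ define
$$g_{kj}'=\frac{g_{kj}+A_k^*-A_{kj}}{1+\sum_i(A_k^*-A_{ki})},\qquad t_k'=\min\big\{\eta,\max\{t_*,\,t_k+A_k^*-1\}\big\}.$$
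By (i) this is a continuous self-map, so Brouwer's theorem gives a fixed point. At that point
$$g_{kj}\sum_i(A_k^*-A_{ki})=A_k^*-A_{kj}.$$
Choose $j$ with $A_{kj}=A_k^*>0$. Then $g_{kj}>0$, so the sum vanishes. Hence every $A_{ki}$ equals $A_k^*$, and in particular every gap has positive length.

If $A_k^*>1$, the fixed point equation forces $t_k=\eta$, contradicting (iii). If $A_k^*<1$, it forces $t_k=t_*$, contradicting (ii). So $A_{kj}=1$ for all $k$ and $j$.

Thus $E$ consists of disjoint compact intervals inside the rods $I_k$, the data $\mathcal D_E$ are admissible, and $\alpha_E=0$ on every bounded axis rod. By Proposition 4(b) and (c), $\Phi_E$ defines a regular solution. Its rod structure is the given one with $Km+2$ rings added. ∎
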